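\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Endoscopy and Langlands duality for skein homology]{Endoscopy and Langlands duality for the skein homology of 3-manifolds}
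\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Hausel--Thaddeus conjecture for every closed oriented 3-manifold. For generic quantum parameter, the framed derived skein modules of $\SL_n$ and $\PGL_n$ have the same dimension in each homological degree. The same holds for all Langlands dual quotients of $\SL_n$.

The duality is generated by two symmetries, parallel to the two isomorphisms in the endoscopic decomposition of Maulik and Shen. One is a Galois conjugation of the parameter. For the other, we localize the whole skein complex on a non-archimedean space of almost flat connections.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
Let $C$ be a complex projective curve of genus at least $2$, and let $\CM$ be the moduli space of stable $\SL_n$-Higgs bundles on $C$ of degree prime to $n$. The group $\mathrm{Pic}^0(C)[n]$ acts on $\CM$, and the quotient is the $\PGL_n$-moduli space. Hausel and Thaddeus \cite{HT} conjectured that the two spaces have the same stringy Hodge numbers, and this was proved in \cite{GWZ}. Maulik and Shen explained the equality by endoscopy.

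\begin{thm}[Maulik--Shen \cite{MS}]\label{thmMS}
If $\gamma\in \mathrm{Pic}^0(C)[n]$ corresponds to the character $\kappa$ under the Weil pairing, and its fixed locus $\CM_\gamma$ has codimension $2d_\gamma$, then
$H^i(\CM,\BC)_\kappa\simeq H^{i-2d_\gamma}(\CM_\gamma,\BC)_\kappa$.
\end{thm}

They also construct a second isomorphism, the transfer. It changes the character $\kappa$, and comes from the disconnectedness of the endoscopic moduli space.

In the gauge theory of Kapustin and Witten \cite{KW}, these are statements about the manifold $C\times S^1$. The theory assigns a graded vector space to \emph{every} closed oriented 3-manifold, and predicts that Langlands dual groups give the same answer. The degree zero part is modelled by the skein module, for which the prediction is a conjecture of Ben-Zvi, Gunningham, Jordan, and Safronov \cite{Jo}. For $C\times S^1$, that part should see a single cohomological degree of $\CM$. The analogue of the Hausel--Thaddeus conjecture therefore concerns the whole derived skein module. We prove it in type A.

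\subsection{Skein homology}
Let $M$ be a closed connected oriented 3-manifold with a Heegaard splitting $H_1\cup_\Sigma H_2$ of genus $g$. Let $\Sigma^\circ$ be $\Sigma$ minus a disc. We work over $\BC(t)$ with $q=t^n$. For a quotient $G$ of $\SL_n$, the internal skein algebra $A$ of $\Sigma^\circ$ is a $U_q(\mathfrak{sl}_n)$-equivariant quantization of $\CO(G^{2g})$. The handlebodies define a left $A$-module $\CH_1$ and a right $A$-module $\CH_2$ \cite{BBJ,GJS}. The \emph{skein homology} of $M$ is
\[
\SH_i(M;G)=\Tor_i^A(\CH_2,\CH_1)^{U_q(\mathfrak{sl}_n)} .
\]
It does not depend on the splitting (Section \ref{handles}), and $\SH_0$ is the usual skein module \cite{GJS}. Skein homology is the derived skein module of $M$ minus a ball. It quantizes the derived scheme of framed local systems, and is the algebraic counterpart of the framed Floer homology of \cite{AM}.

\begin{thm}\label{main}
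Let $n=mm'$. For every $M$ and every $i\geq 0$,
\[
\dim \SH_i(M;\SL_n/\mu_m)=\dim \SH_i(M;\SL_n/\mu_{m'})<\infty .
\]
In particular $\SH_*(M;\SL_n)\simeq \SH_*(M;\PGL_n)$ as graded vector spaces.
\end{thm}

\subsection{Endoscopic decompositions}
We identify $\mu_n$ with $\BZ/n$ and put
\[
\Gamma=H^1(M,\BZ/n),\qquad \hat\Gamma=H_1(M,\BZ/n)=H^2(M,\BZ/n).
\]
A class $b\in H^2(M,\BZ/n)$ twists the $\SL_n$-theory. The twisted homology is graded by the class $a\in H_1(M,\BZ/n)$ of a skein. We denote the resulting \emph{sectors} by $\SH_i(M)^b_a$. Define $\nu\in\hat\Gamma$ to be $0$ for $n$ odd, and by
\[
\langle\gamma,\nu\rangle=\tfrac n2\,\langle\gamma\cup\beta\gamma,[M]\rangle
\]
for $n$ even, where $\beta$ is the Bockstein. Note that $2\nu=0$.

\begin{thm}\label{sectors}
The sectors are finite dimensional, and for all $i,a,b$ we have
\begin{enumerate}
\item[(a)] \emph{(endoscopy)} $\dim\SH_i(M)^b_a=\dim\SH_i(M)^{a+b+\nu}_a$;
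\item[(b)] \emph{(transfer)} $\dim\SH_i(M)^b_a=\dim\SH_i(M)^{b}_{a+b+\nu}$.
\end{enumerate}
\end{thm}

For $M=C\times S^1$ we have $\nu=0$. The class $b$ records the degree and the element $\gamma$, and $a$ records $\kappa$. Then (a) has the shape of Theorem \ref{thmMS}, and (b) has the shape of the transfer. This dictionary is only motivation: we neither prove nor use a comparison between $\SH_*(C\times S^1)$ and $H^*(\CM)$. We also do not construct canonical isomorphisms.

\subsection{Idea of the proof}
Part (a) comes from the substitution $t\mapsto e^{\pi i/n}t$. It requires the skein complex over $\BC(t)$, without any completion.

Part (b) has a classical explanation. The Chern--Simons invariant is locally constant on flat connections, and tensoring with $\gamma\in\Gamma$ shifts it by $\langle\gamma,b+\nu\rangle/n$. But flat connections only govern the completion of the skein complex at $t=1$, which need not see all of its homology. We bridge this gap in three steps. Put $t=e^h$.

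First, skein cohomology is computed by functionals whose poles at $h=0$ grow linearly with the length of a skein (Section \ref{growth}). These live on connections over $\BC((h))$ with large but bounded holonomy. Second, we may subdivide $M$ and spread this bound over many edges, without changing the homotopy type of the complex (Section \ref{subdiv}). Third, when the bound on each edge is small, the differential is local and the complex is supported on almost flat connections. There a Chern--Simons argument still separates the components (Section \ref{local}).

\subsection{Relation to other work}
On a curve, the P=W question raised in \cite{MS} has recently been addressed for $\SL_n$ in \cite{OA} and for reductive groups in \cite{Su}. For 3-manifolds, the results we know concern special families. See \cite{Jo,GJV} for skein modules, and \cite{Ka} for the Donaldson--Thomas cohomology of the 3-torus in prime rank.

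Several ingredients have precedents. Holonomicity was used to study finiteness of skein modules in \cite{GJS,JR}. Section \ref{weyl} adapts arguments of Bernstein and Joseph, as Sabbah \cite{Sa} did for quantum tori. The matrices in Section \ref{embed} go back to Alekseev \cite{Al} and Hayashi \cite{Ha}. For $n=2$, the substitution in (a) is related to work of March\'e \cite{Ma}. Section \ref{CS} uses the construction of a bundle from an almost flat cocycle, as in \cite{CGM}.

\section{Skein complexes}

\subsection{Conventions}
From now on $G=\SL_n$, $V$ is its standard representation, and $\CC$ is the ribbon category of $U_q(\mathfrak{sl}_n)$. Put $R=\BC[[h]]$ and $t=e^h$. Let $\BK$ be the completed algebraic closure of $\BC((h))$. Extending scalars from $\BC(t)$ to $\BK$ changes no dimension. By \cite{Dr}, over $R$ the category $\CC$ is $\mathrm{Rep}(G)\otimes R$, with associator and braiding given by power series in $h$ times Casimir tensors.

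We use the following facts from \cite{BBJ,Co,GJS}. Skein modules glue by tensor product over the skein category of a surface. Modules over the skein category of $\Sigma^\circ$ are equivariant $A$-modules, and $A$ is generated by the entries of the holonomy matrices of standard generators of $\pi_1(\Sigma^\circ)$. Finally, let $H$ be a regular neighbourhood of a graph with vertex set $Q_0$ and edge set $Q_1$. If boundary points near the vertices are labelled by an object $Z$, then
\begin{equation}\label{spin}
\Sk(H;Z)=\big(\CO(G^{Q_1})\otimes Z\big)^{G^{Q_0}}\otimes R .
\end{equation}
This module has an $R$-basis of \emph{spin networks}, adapted to the Peter--Weyl decomposition on each edge.

\subsection{Attaching handles}\label{handles}
For $z\in\mu_n$, a disc with flux $z$ defines a module over the skein category of the annulus. It has a resolution $P_z$ over $R$ whose terms are represented by objects of $\CC$ with trivial central character. To construct it, filter the morphism spaces by degree and pass to Rees modules. Their graded pieces are finite free $R$-modules. Modulo $h$ we get an equivariant cyclic module over a finitely generated commutative ring, and a graded free resolution of it lifts by Nakayama's lemma. The reduction of $P_z$ is a free resolution of the point $z\in G$ over $\CO(G)$.

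A class $\chi\in H^1(\Sigma,\mu_n)$ acts on $A$ by rescaling holonomies, and gives a twisted module $\CH_2^\chi$. Let $c=(c_1,\dots,c_g)$ be a complete system of meridians of $H_2$. Placing $P_{\chi(c_j)}$ in an annulus around each $c_j$ gives a complex $P(c)$ in the skein category of $\Sigma^\circ$.

\begin{lem}\label{res}
The complex $P(c)$ is a projective resolution of $\CH_2^\chi$.
\end{lem}

\begin{proof}
The manifold $\Sigma^\circ\times[0,1]$ is obtained from the thickened annuli by attaching 1-handles. By \eqref{spin}, its skein module is a sum of representable modules over the product of the annulus categories. So $P(c)$ has homology only in degree zero. By gluing, this homology is the skein module of the union of $\Sigma^\circ\times[0,1]$ with the 2-handles, which is $H_2$.
\end{proof}

Hence the \emph{skein complex}
\[
K=\Sk(H_1;P(c))
\]
computes twisted skein homology after tensoring with $\BK$. A change of $c$ changes $K$ by a homotopy equivalence given by skeins in a collar of $\Sigma$. The proof of Lemma \ref{res} also shows that adding a cancelling pair of handles does not change the homology. Independence of the splitting follows by the Reidemeister--Singer theorem. All of this respects the grading by $H_1(M,\BZ/n)$.

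\subsection{Sectors}
Put $\Lambda=H_1(\Sigma,\BZ/n)$, and let $\Lambda_k$ be the kernel of $\Lambda\to H_1(H_k,\BZ/n)$. Then
\[
\Lambda/(\Lambda_1+\Lambda_2)=\hat\Gamma,\qquad \Lambda_1\cap\Lambda_2=H_2(M,\BZ/n)=\Gamma .
\]
The algebra $A$ is graded by $\Lambda$, and $\CH_k$ by $\Lambda/\Lambda_k$. Since holonomy matrices are invertible, $A$ is strongly graded. Therefore $\Tor^A$ is the space of coinvariants of a natural action of $\Lambda$ on $\Tor^{A_0}$. Put
\[
T(u_1,u_2)=\Tor_*^{A_0}\big((\CH_2)_{u_2},(\CH_1)_{u_1}\big)^{U_q(\mathfrak{sl}_n)} .
\]
An element $x\in\Lambda$ maps $T(u_1,u_2)$ to $T(u_1+x,u_2-x)$. The orbits of pairs $(u_1,u_2)$ are indexed by $a=u_1+u_2\in\hat\Gamma$, and their stabilizer is $\Gamma$. So the degree $a$ part of the $\chi$-twisted homology depends only on $b=\chi|_\Gamma$. It is
\begin{equation}\label{coinv}
\SH_*(M)^b_a=\big(T(u_1,u_2)\otimes b\big)_\Gamma .
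\end{equation}

\begin{lem}\label{quot}
For $n=mm'$ we have
\[
\dim\SH_i(M;\SL_n/\mu_m)=\frac{|\hat\Gamma|}{|m\hat\Gamma|\,|m'\hat\Gamma|}\sum_{a\in m\hat\Gamma,\ b\in m'\hat\Gamma}\dim \SH_i(M)^b_a .
\]
\end{lem}

\begin{proof}
The algebra and the modules for $\SL_n/\mu_m$ are the parts of $A$ and $\CH_k$ whose degree is a multiple of $m$. So we take coinvariants of $m\Lambda$ on pairs $(u_1,u_2)$ divisible by $m$. The orbits are indexed by $H_1(M,\BZ/m')=\hat\Gamma/m'\hat\Gamma$, which maps onto $m\hat\Gamma$. The stabilizer is the $m'$-torsion subgroup of $\Gamma$, whose annihilator is $m'\hat\Gamma$. Now apply \eqref{coinv}.
\end{proof}

\subsection{Proof of Theorem \ref{sectors} (a)}
Apply the automorphism $\sigma:t\mapsto e^{\pi i/n}t$ of $\BC(t)$ to the structure constants of $\CC$. The sectors of the resulting category $\CC^\sigma$ have the same dimensions as those of $\CC$.

The braiding on $V\otimes V$ has eigenvalues $t^{-1}q$ and $-t^{-1}q^{-1}$, and $\sigma$ multiplies both by $\xi=e^{\pi i(n-1)/n}$. Let $\CP$ be the pointed ribbon category of the lattice $A_{n-1}$. Its simple objects $j\in\BZ/n$ have self-braiding $\xi^{j^2}$. By the reconstruction theorem of \cite{KaW}, the braided category $\CC^\sigma$ is the subcategory of $\CC\boxtimes\CP$ spanned by the objects $Z\boxtimes j$ with $Z$ of central character $j$. The ribbon structures differ by the sign $(-1)^{(n-1)j}$. A spin structure on $M$ removes this sign, compatibly with gluing, as in \cite{Ba}.

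The skein algebra of $\CP$ is spanned by elements $e_x$, $x\in H_1(\Sigma,\BZ)$, with
\[
e_xe_y=\xi^{x\cdot y}e_{x+y},\qquad e_{nx}=1 .
\]
The module $N_k$ of the handlebody $H_k$ is generated by a vector fixed by $e_x$ for all integral classes $x$ which bound in $H_k$. It has one line $N_{k,u}$ in each degree $u\in\Lambda/\Lambda_k$. Passing from $\CC$ to $\CC^\sigma$ thus replaces $T(u_1,u_2)$ by
\[
T(u_1,u_2)\otimes N_{2,u_2}\otimes N_{1,u_1},
\]
where $x\in\Gamma$ acts on the last two factors by $e_x^{-1}\otimes e_x$.

To compute this scalar, choose integral lifts $x_k$ of $x$ which bound in $H_k$, and write $x_1-x_2=ny$. Then $e_{x_1}=(-1)^{(n-1)x_2\cdot y}e_{x_2}$. The class $y$ represents the Bockstein of $x$, so this sign is the value of $\nu$ on $x$. Moving from degree $(0,0)$ to degree $(u_1,u_2)$ contributes the commutator $\xi^{\pm2x\cdot(u_1+u_2)}$, which is the value of $\mp a$ on $x$. By \eqref{coinv}, the sector $(a,b)$ of $\CC^\sigma$ is the sector $(a,b\mp a+\nu)$ of $\CC$. The two signs give mutually inverse operations, and (a) follows. \qed

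\section{Growth of skein functionals}\label{growth}

\subsection{Overview}
The degree of a spin network is the total number of boxes in the colours of its edges. A $\BK$-valued functional $\varphi$ on \eqref{spin} is \emph{tempered} if there is a constant $C$ with $|\varphi(v)|\leq C^{1+\deg v}$ for all spin networks $v$. This does not depend on the spine of the handlebody, since a change of spine is defined over $R$ and distorts degrees at most linearly.

\begin{thm}\label{tempered}
The homology groups of $K\otimes\BK$ are finite dimensional. The inclusion of the tempered functionals in $\mathrm{Hom}_R(K,\BK)$ is a quasi-isomorphism.
\end{thm}

For a $\BK$-vector space $F$ with a graded basis, let $\CE(F)$ be the quotient of its full dual by the tempered functionals. Taking invariants is a projection which is defined over $R$ and preserves degree. So it suffices to prove, over $\BK$, that
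\begin{equation}\label{goal}
\dim\Tor_i^A(\CH_2^\chi,\CH_1)<\infty,\qquad \Ext_A^*(\CH_2^\chi,\CE(\CH_1))=0 .
\end{equation}
We do this by passing to a $q$-Weyl algebra.

\subsection{The $q$-Weyl algebra}\label{weyl}
Let $F=\BK[x_1,\dots,x_r]$. Let $W$ be the algebra of operators on $F$ generated by $x_i,\partial_i,y_i^{\pm1}$, where $\partial_ix_i^k=[k]_qx_i^{k-1}$ and $y_ix_i^k=t^kx_i^k$. It is a Noetherian domain of Gelfand--Kirillov (GK) dimension $2r$. Write $W_{\leq N}$ for the span of the words of length at most $N$.

\begin{lem}\label{bern}
Over any extension of $\BK$, the algebra $W$ is simple, and every nonzero $W$-module has GK dimension at least $r$.
\end{lem}

\begin{proof}
Let $0\neq p\in W_{\leq N}$. Taking $O(N)$ twisted commutators with the $y_i$ isolates one $\BZ^r$-homogeneous component of $p$. Multiplying by a monomial gives a nonzero Laurent polynomial $f(y)$ of degree $O(N)$. The twisted commutator $fx_i-t^cx_if$ removes the terms with $y_i$-exponent $c$, and multiplies the others by $x_i$ and nonzero scalars. After $O(N)$ such steps we reach a single monomial $x^ay^c$. Twisted commutators with the $\partial_i$ reduce it to a unit.

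Thus $1\in W_{\leq CN}\,p\,W_{\leq CN}$ with $C$ independent of $p$ and $N$. So $W$ is simple. For a nonzero element $v$ of a right module, it also follows that $W_{\leq N}$ embeds in $\mathrm{Hom}(vW_{\leq CN},vW_{\leq (C+1)N})$. This gives the bound.
\end{proof}

\begin{lem}\label{holo}
Let $N$ be a finitely generated right $W$-module of GK dimension at most $r$. Then each $\Tor_i^W(N,F)$ is finite dimensional, and $\Ext_W^*(N,\CE(F))=0$.
\end{lem}

\begin{proof}
Grade $W$ by $\deg x_i=1$, $\deg\partial_i=-1$, $\deg y_i=0$, and take the associated increasing filtration. Its Rees algebra is $W[\tau]$, which is Noetherian. Choose a good filtration on $N$ and a filtered free resolution $P$ with finitely generated terms, such that $\gr P$ resolves $\gr N$. The Rees module of $N$ has GK dimension at most $r+1$, and $\tau$ is regular on it. So $\gr N$ has GK dimension at most $r$.

The formula $e(v)=t^{\deg v}\,v\,y_1\cdots y_r$ defines a natural endomorphism of graded right $W$-modules. We claim that $f(e)$ kills $\gr N$ for some polynomial $f\neq0$. Otherwise $\gr N\otimes_{\BK[e]}\BK(e)\neq0$. By Lemma \ref{bern} it has GK dimension at least $r$ over $\BK(e)$. Multiplying by powers of $e$, we find that $\gr N$ has GK dimension at least $r+1$ over $\BK$, a contradiction.

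Hence $f(e)$ is null-homotopic on $\gr P$. Lifting the homotopy gives a null-homotopic endomorphism $\pi$ of $P$. On the part of $P_i\otimes_WF$ of total degree $d$, it acts as
\[
f(t^d)+(\text{terms which lower the degree}),
\]
and its matrix entries are bounded uniformly in $d$. Since $|t^d-t^{d'}|=|h|$ for $d\neq d'$, the numbers $|f(t^d)|$ are bounded away from zero for $d\geq d_0$.

So $\pi$ is bijective on the quotient of $P\otimes_WF$ by its subcomplex of degree less than $d_0$. This quotient is therefore acyclic, which gives the first claim. Next, the equation $\varphi\circ\pi=\psi$ can be solved in degrees $d\geq d_0$ by induction on $d$. Each step loses at most a fixed factor, so $\varphi$ is tempered if and only if $\psi$ is. Thus $\pi$ is bijective on $\mathrm{Hom}_W(P,\CE(F))$, and this complex is acyclic.
\end{proof}

\subsection{Skein operators as $q$-difference operators}\label{embed}
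Take $r=gn^2$, and use ordered monomials to identify $F$ with $\CO_q(\mathrm{Mat}_n)^{\otimes g}$. This space is free over the polynomial ring in the $g$ quantum determinants $\delta_j$, and $\CH_1=F/(\delta_j-1)_j$. By the Peter--Weyl theorem, $F$ is a sum of tensor products of $2g$ representations, one for each end of each handle of $H_1$. Let $Y\subset W^\times$ be the group of scalar multiples of monomials in the $y_i$. Let $E_j\in Y$ be $t$ raised to the degree in the $j$-th matrix.

For a $U_q(\mathfrak{gl}_n)$-module $S$, the two braidings $S\otimes V^*\to V^*\otimes S$ are an upper and a lower triangular matrix $L^\pm$ of operators on $S$. Their diagonal entries are $q^{\pm\mathrm{weight}}$, and they multiply under tensor products. Let $L^\pm_{\leq k}$ be these matrices for the first $k$ handle ends, and $L^\pm_{(j)}$ those for the first end of the $j$-th handle. Let $X_j$ be the matrix of left multiplications by the generators of the $j$-th factor. Carrying a $V^*$-strand around the first $k$ ends, around the $j$-th handle, or along it gives the holonomy matrices
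\begin{equation}\label{holonomy}
\begin{gathered}
\omega_k=L^+_{\leq k}(L^-_{\leq k})^{-1},\qquad
\alpha_j=L^-_{\leq 2j-2}\,L^+_{(j)}(L^-_{(j)})^{-1}\,(L^-_{\leq 2j-2})^{-1},\\
\beta_j=L^-_{\leq 2j-2}\,X_j\,(L^-_{\leq 2j})^{-1}.
\end{gathered}
\end{equation}
The braidings of $\CC$ differ from those of $U_q(\mathfrak{gl}_n)$ by powers of the $E_j$.

All these operators lie in $W$, by the oscillator realization \cite{Ha}. We recall its form for one matrix. The algebra $\CO_q(\mathrm{Mat}_n)$ is the braided tensor product of its $n$ columns. For the $k$-th column, the Hecke relation shows that the braiding matrices $l_k^\pm$ satisfy $l_k^+-l_k^-=\xi_k\eta_k$. Here $\xi_k$ is a column vector with entries $x_{ak}$, and $\eta_k$ is a row vector with entries $\partial_{ak}$, up to factors in $Y$. We have $L^\pm_{(j)}=l_1^\pm\cdots l_n^\pm$, and the $k$-th column of $X_j$ is $X_{j,k}=l_1^+\cdots l_{k-1}^+\xi_k$. The other end of the handle is treated in the same way, using rows.

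Let $D_j$ be the matrix over $W$ with rows $D_{j,k}=\eta_k(l_1^-\cdots l_k^-)^{-1}$. A telescoping sum gives
\begin{equation}\label{tele}
1+\sum_{p\leq k}X_{j,p}D_{j,p}=(l_1^+\cdots l_k^+)(l_1^-\cdots l_k^-)^{-1}.
\end{equation}
Taking $k=n$, we obtain
\begin{equation}\label{deriv}
\beta_j^{-1}(\alpha_j-1)=L^-_{\leq 2j}\,D_j\,(L^-_{\leq 2j-2})^{-1}.
\end{equation}

Let $B\subset W$ be generated by the $\delta_j$ and the entries of \eqref{holonomy}, formed with the braidings of $\CC$. It is $\BZ^g$-graded, and the $\delta_j$ are central in it.

\begin{lem}\label{rees}
The Koszul complex of $B$ on the elements $\delta_j-1$ resolves $A$.
\end{lem}

\begin{proof}
The graded algebra $B'=B[\delta_j^{-1}]$ is free over $\BK[\delta_j^{\pm1}]$, so there is no higher homology. A homogeneous element of $B'$ which acts by zero on $\CH_1$ is zero. Hence $B/(\delta_j-1)_j$ is the image of $A$ in $\mathrm{End}(\CH_1)$.

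It remains to see that $\CH_1$ is faithful. Over $R$ its annihilator is saturated, and reduces to a Poisson ideal of $\CO(G^{2g})$ which vanishes at the trivial representation. The Poisson structure is nondegenerate at that point \cite{GaJS}. So the reduction is zero, and so is the annihilator.
\end{proof}

\subsection{Flatness}
Let $A^+\subset W$ be generated by $B$, the $E_j^{\pm1}$, and the entries of \eqref{deriv}. It is also contained in the algebra
\[
A'=\bigoplus_{k\in\BZ^g}B'E^k
\]
of operators on $F[\delta_j^{-1}]$. The sum is direct because its terms are distinct eigenspaces for conjugation by the $\delta_j$.

\begin{lem}\label{ore}
Let $S$ be a commutative group of units in an algebra, finitely generated modulo scalars, which acts diagonalizably by conjugation. Let $A_1$ be a finitely generated subalgebra, and let $A_1^{\loc}$ be generated by $A_1$ and the inverses of the elements of $A_1\cap S$. Then
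\[
A_1^{\loc}=\bigcup_{s\in A_1\cap S}A_1s^{-1}=\bigcup_{s\in A_1\cap S}s^{-1}A_1 .
\]
In particular $A_1^{\loc}$ is flat over $A_1$. Tensoring with it does not raise GK dimension.
\end{lem}

\begin{proof}
For $s\in A_1\cap S$, the $s$-eigencomponents of $a\in A_1$ are linear combinations of the $s^jas^{-j}$ with $j\geq0$. So they lie in $A_1s^{-k}$ for some $k$. Repeat this for finitely many $s$ which generate the same group as $A_1\cap S$ modulo scalars, and let $s_0$ be their product. Then $A_1^{\loc}$ is generated by finitely many joint eigenvectors $v$ with $vs_0^k\in A_1$. A product $v_1\cdots v_N$ is a scalar multiple of $(v_1s_0^k)\cdots(v_Ns_0^k)s_0^{-kN}$, and also of $s_0^{-kN}(v_1s_0^k)\cdots(v_Ns_0^k)$. All the claims follow.
\end{proof}

\begin{prop}\label{flat}
The algebra $W$ is flat over $A^+$, and tensoring with it does not raise GK dimension.
\end{prop}

\begin{proof}
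Apply Lemma \ref{ore} to $A^+$ and $Y$, and call the result $A^{\loc}$. Then $A^{\loc}\cap Y$ is a group. The pivots in the Gauss elimination of $\omega_k$ lie in $Y$, so the elimination can be carried out in $A^{\loc}$. Thus, if $\Delta_k$ is the diagonal part of $L^-_{\leq k}$, the matrix $L^-_{\leq k}\Delta_k^{-1}$ is invertible over $A^{\loc}$. By \eqref{holonomy} and \eqref{deriv}, the matrices
\[
\Delta_{2j-2}X_j\Delta_{2j}^{-1},\qquad \Delta_{2j}D_j\Delta_{2j-2}^{-1}
\]
have entries in $A^{\loc}$. Hence so does the conjugate of \eqref{tele} by $\Delta_{2j-2}$. As $j$ and $k$ vary, its pivots generate a subgroup of finite index in $Y/\BK^\times$, and they lie in $A^{\loc}$.

A subgroup of finite index in $Y$ has the same eigenspaces in $W$ as $Y$ itself. So $Y$ normalizes $A^{\loc}$, and $YA^{\loc}$ is a ring. It contains the entries of $X_j$ and $D_j$. By Gauss elimination in \eqref{tele} it contains those of all $l_k^\pm$, hence those of $\xi_k$ and $\eta_k$. Therefore $W=YA^{\loc}$ is a finite normalizing extension of $A^{\loc}$.

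For such extensions, every prime of the subring is minimal over the contraction of a prime \cite[Chapter 10]{MR}. As $W$ is a simple domain, $A^{\loc}$ is simple. So $W$ is a finite sum of simple bimodules $yA^{\loc}$, $y\in Y$, and hence the direct sum of some of them. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{tempered}}
The cyclic $A$-module $\CH_2^\chi$ has GK dimension $g(n^2-1)$. Regard it as a $B'$-module. Lemma \ref{ore}, applied to the group generated by the $\delta_j$, gives $B'\otimes_BA^+=A'$. Since $A'$ is free over $B'$,
\[
\CH_2^\chi\otimes^L_BA^+=\CH_2^\chi\otimes_{B'}A'=\bigoplus_{k\in\BZ^g}\CH_2^\chi E^k .
\]
This module has GK dimension at most $g(n^2-1)+g=r$. By Proposition \ref{flat}, the complex $N=\CH_2^\chi\otimes_B^LW$ is a cyclic module of GK dimension at most $r$.

Since $F\simeq\BK[\delta_1,\dots,\delta_g]\otimes\CH_1$ compatibly with bases, the Koszul complexes of the $\delta_j-1$ on $F$ and on $\CE(F)$ resolve $\CH_1$ and $\CE(\CH_1)$. By Lemma \ref{rees} and change of rings,
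\begin{align*}
\Tor_*^A(\CH_2^\chi,\CH_1)&=\Tor_*^B(\CH_2^\chi,F)=\Tor_*^W(N,F),\\
\Ext^*_A(\CH_2^\chi,\CE(\CH_1))&=\Ext^*_B(\CH_2^\chi,\CE(F))=\Ext^*_W(N,\CE(F)).
\end{align*}
Now \eqref{goal} follows from Lemma \ref{holo}. \qed

\section{Subdivision}\label{subdiv}

\subsection{Cubulations}
Triangulate $M$, with vertex set $I$. Then
\[
M\simeq\{p\in[0,1]^I:\ \mathrm{supp}(p)\text{ spans a simplex},\ \max_i p_i=1\}.
\]
Dividing each coordinate interval into at least two pieces gives a cubulation $Q$ of $M$. A \emph{layer} is one piece of one coordinate interval. Each edge of $Q$ belongs to one layer. The cubes crossing a given layer form the product of a square complex with an interval.

We take $H_1$ to be a neighbourhood of the 1-skeleton. Each square $f$ gives a meridian of $H_2$. The squares not crossed by a spanning tree of the dual graph form a complete system. The values $z_f=\chi(\partial f)$ form a cocycle which represents $b$, and every such cocycle arises from some $\chi$.

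\subsection{Completions}
It will be useful to have an auxiliary scalar gauge field. Put $\tilde G=G\times\mathbb{G}_m$, and give $\mathrm{Rep}(\mathbb{G}_m)$ its symmetric braiding. The skein modules of $H_1$ for $\tilde G$ are $\Sk(H_1;Z)\otimes R[H_1(H_1,\BZ)]$. Let $\tilde K(Q)$ be the tensor product of $K$ with the Koszul resolution of the trivial module over this group ring, formed using a basis of $H_1(H_1,\BZ)$. The standard contraction of the Koszul complex changes degrees at most linearly. So $\tilde K(Q)$ has the same homology as $K$, and Theorem \ref{tempered} holds for it.

For $(g,\ell)\in\tilde G$ put $x=\ell g\in\mathrm{GL}_n$. We filter $\CO(\tilde G)$ by giving degree one to $\ell^{\pm1}$ and to the entries of $x^{\pm1}$. The filtered pieces are sums of Peter--Weyl blocks. A spin network therefore has a degree $d_j$ in each layer $j$, obtained by summing over the edges of that layer.

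Given rational \emph{weights} $w_j\geq0$, we give a spin network the norm $|h|^{-\sum w_jd_j}$. Let $\hat K(Q,w)$ be the completion of $\tilde K(Q)\otimes\BK$ for which the spin networks form an orthogonal basis. A skein in the collar raises degrees by a bounded amount, so it acts continuously. Thus $\hat K(Q,w)$ is a complex of Banach spaces. Up to homotopy equivalence, it is independent of the meridians, the resolutions, and the basis.

\begin{prop}\label{subdivide}
Let $Q'$ be obtained from $Q$ by cutting a layer of weight $w_0$ into two layers of weights $w_1+w_2=w_0$. Then $\hat K(Q',w')$ and $\hat K(Q,w)$ are homotopy equivalent. The equivalence respects the grading by $\hat\Gamma$, and commutes with the maps given by scaling all weights down.
\end{prop}

We call the edges and squares crossing the given layer \emph{vertical}. In $Q'$ they split into lower ones (layer 1) and upper ones (layer 2), separated by a middle level. We put the flux on the upper squares. The proof moves all the weight to layer 2 and then collapses layer 1.

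\subsection{Proof of Proposition \ref{subdivide} (Step 1): filtered resolutions}
The given layer has a parallel neighbour, so some spanning tree of the dual graph crosses no vertical square. We use the corresponding meridians for $Q$. For $Q'$ we replace each vertical square by its two halves. The vertical squares of $Q$ are part of a basis of $H_1(H_1,\BZ)$. For $Q'$ we use the basis consisting of their halves and the remaining loops.

For each vertical square we change the resolution. Mark its annulus at the four corners. Morphisms in the $\tilde G$-skein category are then spin networks on the boundary of the square. They are bifiltered by their total degree on the vertical sides and on the horizontal sides. Give the disc module the quotient bifiltration induced by the empty skein. As in Section \ref{handles}, it has a strictly bifiltered resolution. We use this in place of the homotopy equivalent product of $P_z$ with a Koszul complex. We use the same resolution for an upper square and for the corresponding square of $Q$.

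Two arcs joining opposite corners along different sides of the square have bidegree $(1,1)$ and are isotopic in the disc. So, modulo $h$, the Rees module of the disc is killed by the homogeneous relation
\begin{equation}\label{square}
x_{e_2}x_{e_1}=z^{\pm1}x_{e_4}x_{e_3}.
\end{equation}
Here $e_1e_2$ and $e_3e_4$ are the two paths between any ordered pair of opposite corners, and a reversed edge carries $x^{-1}$.

For the other squares and loops, we shift the degrees of the terms so that the differentials are filtered. Now $\tilde K(Q')$ and $\tilde K(Q)$ are filtered by all layers at once. The graded pieces of each term are finite free $R$-modules.

\subsection{Step 2: moving the weight}
\begin{lem}\label{band}
For each $i$, the group $H_i(\gr\tilde K(Q')/h)$ lives in multidegrees with $|d_1-d_2|$ bounded.
\end{lem}

\begin{proof}
The complex $\gr\tilde K(Q')/h$ is the gauge invariant part of a tensor product of complexes of finite free modules over $\gr\,\CO(\tilde G^{Q'_1})$. Since $\ell^{\pm n}=\det x^{\pm1}$, this ring is finite over the polynomial ring in the entries of independent matrices $x_e,x_e^{-}$, which stand for $x_e^{\pm1}$. So $H_i$ is a finitely generated module over the invariants of that polynomial ring. These are generated by traces of closed edge paths \cite{LP}.

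Before taking invariants, the homology is killed by \eqref{square} for every vertical square. It is also killed by $x_e^-x_e$ and $x_ex_e^-$, which vanish in the associated graded ring. A closed path with $d_1>d_2$ must, at some point, reach the middle level from below and leave it downwards. Using \eqref{square}, we push this portion to the bottom level one square at a time. We are left with a vertical edge followed by its reverse. So the trace of the path kills $H_i$. The same holds if $d_2>d_1$. Thus only generators with $d_1=d_2$ act nontrivially, and the lemma follows.
\end{proof}

Split each graded piece of $\tilde K(Q')$ into a contractible complex and a complex whose differential vanishes modulo $h$. The rest of the differential lowers the multidegree. So the homological perturbation series terminate on each element, and give a filtered homotopy equivalence over $R$ from $\tilde K(Q')$ to a smaller complex. By Lemma \ref{band}, each term of the smaller complex has a basis on which $|d_1-d_2|$ is bounded.

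Filtered $R$-linear maps extend to all our completions. On the smaller complex, the weights $(w_1,w_2)$ and $(0,w_0)$ give equivalent norms. We may therefore assume that $w_1=0$.

\subsection{Step 3: collapsing the lower layer}
Attaching 2-handles along the lower squares turns the handlebody of $Q'$ into that of $Q$, and turns the upper squares into the vertical squares of $Q$. The augmentations of the lower resolutions give a chain map
\[
\tilde K(Q')\to\tilde K(Q).
\]
It is filtered for all layers other than layer 1, whose degree we now ignore.

The disc module of a lower square is the skein module of a ball. It consists of spin networks on the three sides other than the middle edge. Its filtration is by the degree on the bottom edge, because a strand on the middle edge can be pushed to the bottom with the same colour. Modulo $h$, its Rees module is thus obtained by solving for the middle edge in terms of the other three.

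Each middle edge lies on exactly one lower square, and the Rees ring of an edge is flat over the Rees parameter. So these eliminations are Tor-independent. Our chain map is therefore a quasi-isomorphism of Rees complexes modulo $h$, and hence of associated graded complexes modulo $h$.

It follows that the graded pieces of its cone become contractible after $h$-adic completion. As in Step 2, the contractions assemble to a filtered contraction. Since $w_1=0$, this extends to the Banach completion. None of the maps in Steps 2 and 3 depends on the weights. This proves Proposition \ref{subdivide}. \qed

\section{Almost flat connections}\label{local}

\subsection{Overview}
Fix an integer $i_0$. In this section all weights are at most $\epsilon$, where $\epsilon>0$ is rational and sufficiently small in terms of $n$ and $i_0$. It is essential that $\epsilon$ does not depend on $Q$. We write $C$ for constants which depend only on $n$ and $i_0$, and $\|\cdot\|$ for the maximum norm of a matrix.

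The terms of $\hat K(Q,w)$ are spaces of gauge invariant vector valued analytic functions on the affinoid
\[
\BD=\big\{\|x_e^{\pm1}\|,\ |\ell_e^{\pm1}|\leq|h|^{-w_e}\text{ for all }e\big\}\subset\tilde G^{Q_1},
\]
where $w_e$ is the weight of the layer of $e$. On $\BD$ we have $\|g_e^{\pm1}\|\leq|h|^{-2\epsilon}$. We shrink $\BD$ to the set of almost flat connections, and then study its connected components.

\subsection{Differential operators}
In the description \eqref{spin}, a skein in the collar acts by a series
\begin{equation}\label{series}
\sum_{k\geq0}h^k\Theta_k .
\end{equation}
Here $\Theta_k$ has order at most $2k$ in the left and right invariant vector fields of the edges. Its coefficients are polynomials, whose degree is bounded in terms of the number of strands of the skein along the 1-handles. The leading term $\Theta_0$ is multiplication by the classical value of the skein.

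Indeed, such a skein is a composition of tangles near the vertices and of moves of a marked point along an edge. The former are built from associators, braidings, and dualities, whose $h^k$-coefficients involve $k$ Casimir tensors. The latter are multiplications by a holonomy matrix, composed with operators of the first kind.

Call an affinoid subdomain $U\subset\BD$ \emph{thick} if it is stable under integral gauge transformations, and under left and right multiplication of any edge by elements of $G$ congruent to $1$ modulo $h^{1/3}$. By the Cauchy estimate, invariant vector fields have norm at most $|h|^{-1/3}$ for the supremum norm on $U$. If the coefficients in \eqref{series} have degree at most $d$, then
\begin{equation}\label{cauchy}
\|h^k\Theta_k\|\leq|h|^{k/3-d\epsilon}.
\end{equation}
So collar skeins act on invariant functions on $U$. Identities between them hold coefficientwise in $h$. They persist on the subdomains used below, which are cut out by invariant Laurent conditions or by Weierstrass conditions. We obtain a complex $K(U)$, functorial in $U$, with $K(\BD)=\hat K(Q,w)$. Up to homotopy it is independent of the meridians. Taking invariants is exact here, because averaging is bounded in residue characteristic zero.

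\subsection{Shrinking the domain}
Let $\hol_f\in G$ be the holonomy around a square $f$, and put
\[
U^{\mathrm{af}}=\big\{\|\hol_f-z_f\|\leq|h|^{1/6}\text{ for all squares }f\big\}\subset\BD .
\]
Each of these conditions preserves thickness when $\epsilon$ is small.

\begin{prop}\label{shrink}
The restriction $K(\BD)\to K(U^{\mathrm{af}})$ induces isomorphisms in degrees at most $i_0$, both on homology and on the cohomology of the continuous duals.
\end{prop}

\begin{proof}
We impose the conditions one square at a time. The dual graph has no bridge, so we may assume that the current square $f$ is one of our meridians.

Add a marked point at the base vertex of $f$, labelled by the regular representation. This introduces a new variable $p\in G$, which we restrict to $\|p\|\leq1$. The original complex is the invariant summand for translation of $p$ on the other side. The entries of $p(\hol_f-z_f)p^{-1}$ are now gauge invariant functions, and we can bound them one at a time.

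Let $\phi$ be such an entry, and let $U$ be the current domain. Let $U_\leq$, $U_\geq$, $U_=$ be the thick subdomains on which $|\phi|$ is at most, at least, or equal to $|h|^{1/6}$. Tate's theorem gives an exact sequence
\[
0\to K(U)\to K(U_\leq)\oplus K(U_\geq)\to K(U_=)\to0 .
\]
It suffices to show that $K(U_\geq)$ and $K(U_=)$ are exact in degrees at most $i_0+2$.

Let $d_f$ be the part of the differential coming from $P_{z_f}$. By \eqref{cauchy}, it differs from its classical limit $d_f^0$ by an operator of norm at most $|h|^{1/3-C\epsilon}$ in these degrees. The complex $P_{z_f}/h$ resolves the point $z_f$, so each entry of $g-z_f$ is null-homotopic on it, by a fixed polynomial homotopy. Evaluate this homotopy in the frame $p$ and divide by $\phi$. We get a contraction $\varsigma$ for $d_f^0$ with $\|\varsigma\|\leq|h|^{-1/6-C\epsilon}$. Then
\[
\|d_f\varsigma+\varsigma d_f-1\|\leq|h|^{1/6-2C\epsilon}<1 .
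\]
So $d_f$ is exact in the required range, and so is the total complex.

The statement about duals follows, because exact sequences of Banach spaces of countable type split.
\end{proof}

\subsection{Connected components}\label{CS}
The finite group $Z^1(Q,\mu_n)$ acts by $g_e\mapsto\gamma_eg_e$. Its action on the skein complex defines the grading by $\hat\Gamma$. Consider the affinoid
\[
U_0=\big\{\|g_e^{\pm1}\|\leq|h|^{-2\epsilon},\ \|\hol_f-z_f\|\leq|h|^{1/6}\big\}\subset G^{Q_1}.
\]

\begin{prop}\label{components}
If $\gamma\in Z^1(Q,\mu_n)$ preserves a connected component of $U_0$, then $\langle\gamma,b+\nu\rangle=0$.
\end{prop}

We first prove a statement over the complex numbers.

\begin{lem}\label{instanton}
There is an exponent $C_0$, independent of $Q$, with the following property. Let $g(u)$, $0\leq u\leq1$, be a smooth path in $G^{Q_1}(\BC)$, constant near its ends, with $g(1)=\gamma g(0)$. Suppose that
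\[
\|g_e^{\pm1}\|,\ \|\dot g_e\|\leq \rho(u),\qquad\|\hol_f-z_f\|\leq\theta(u),
\]
where $\rho\geq1$. If $\sup_u\theta\rho^{C_0}$ is sufficiently small in terms of $Q$, then $\langle\gamma,b+\nu\rangle=0$.
\end{lem}

\begin{proof}
For vertices $v,v'$ of a common cube, let $g_{vv'}$ be the holonomy along a fixed shortest path. Up to $O(\theta\rho^C)$, these matrices form a cocycle twisted by a \v{C}ech cocycle representing $b$. Choose smooth functions $\lambda_v$ supported in the open stars, with $\sum\lambda_v^2=1$.

Near a point of $M$, choose a vertex $v_0$ of its cell. Multiply each relevant $g_{vv'}$ by the root of unity which makes it close to $g_{v_0v}^{-1}g_{v_0v'}$, and call the result $\tilde g_{vv'}$. Consider the block matrices
\[
\Pi=(\lambda_v\lambda_{v'}\tilde g_{vv'}),\qquad \Pi_0=(\lambda_v\lambda_{v'}g_{v_0v}^{-1}g_{v_0v'}).
\]
The second is an idempotent of rank $n$, and the induced connection on its image is flat along $M$. The difference $\Pi-\Pi_0$ and its derivatives along $M$ are $O(\theta\rho^C)$. Let $\Pi_1$ be the spectral projection of $\Pi$ for the eigenvalues near $1$. The curvature $\Pi_1\,d\Pi_1\,d\Pi_1$ is $O(\theta\rho^C)$ on pairs of directions tangent to $M$, and $O(\rho^C)$ otherwise.

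Changing $v_0$, or replacing $g$ by $\gamma g$, conjugates $\Pi$ by a constant matrix whose diagonal blocks are roots of unity. So the images of $\Pi_1$ glue to a $\PGL_n$-bundle with connection on $M\times S^1$. Its obstruction class is $\varpi=b\pm\gamma\times[du]$. Each term of a Chern--Weil 4-form contains a curvature component tangent to $M$. Hence the integer $c_2(\mathrm{ad})$ is $O(\sup\theta\rho^{C_0})$ for a universal $C_0$, and it vanishes.

By \cite{Wo}, this forces $\varpi^2=0$ modulo $n$ for $n$ odd. For $n$ even, it forces the Pontryagin square of $\varpi$ to vanish modulo $2n$. Up to sign, these numbers are
\[
2\langle\gamma,b\rangle \bmod n\qquad\text{and}\qquad 2\langle\gamma,b\rangle+n\langle\gamma\cup\beta\gamma,[M]\rangle \bmod 2n .
\]
In both cases $\langle\gamma,b+\nu\rangle=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{components}]
Put $s=h^{1/N}$. We take $N$ so divisible that $N_1=2\epsilon N$ and $N_2=N/6$ are integers and the components of $U_0$ are defined over $\BC((s))$. Let $\mathcal U$ be the spectrum of the $\BC[s]$-subalgebra of $\CO(G^{Q_1})[s^{\pm1}]$ generated by the entries of
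\[
s^{N_1}g_e^{\pm1},\qquad s^{-N_2}(\hol_f-z_f).
\]
Choose a $Z^1(Q,\mu_n)$-equivariant resolution $\mathcal V\to\mathcal U$ which is an isomorphism over $s\neq0$. Then $U_0$ is the generic fibre of the $s$-adic completion of $\mathcal V$. Since $\mathcal V$ is normal, the components of $U_0$ correspond to the connected components of the divisor $\{s=0\}\subset\mathcal V$.

If $\gamma$ preserves one of them, there is a piecewise smooth path in this divisor from a point $y$ to $\gamma y$. The divisor has real codimension two. So we can approximate the path by smooth paths in its complement, from points $y'$ to $\gamma y'$, with uniformly bounded speed and $\sup|s|\to0$. Along these paths we may take
\[
\rho=O(|s|^{-N_1-1}),\qquad\theta=O(|s|^{N_2}).
\]
If $24C_0\epsilon<1$, then $N_2>C_0(N_1+1)$, and $\sup\theta\rho^{C_0}\to0$. Lemma \ref{instanton} applies.
\end{proof}

\section{Langlands duality}

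\subsection{Proof of Theorem \ref{sectors} (b)}
The sectors are finite dimensional by Theorem \ref{tempered}. Fix $i$, $b$, and a cubulation $Q$. For a positive integer $\lambda$, give every layer of $Q$ the weight $\lambda$. Let $H_a(\lambda)$ be the $i$-th cohomology of the continuous dual of the degree $a$ part of $\hat K(Q,\lambda)$. The union of these duals is the complex of tempered functionals. So Theorem \ref{tempered} gives
\[
\varinjlim_\lambda H_a(\lambda)=\big(\SH_i(M)^b_a\otimes\BK\big)^* .
\]
We claim that
\begin{equation}\label{rank}
\dim\SH_i(M)^b_a=\mathrm{rank}\big(H_a(\lambda)\to H_a(\lambda')\big)\qquad\text{for }\lambda'\gg\lambda\gg0 .
\end{equation}

For large $\lambda$, the Banach space $Z$ of cocycles at level $\lambda$ contains a finite dimensional subspace $Z_0$ which maps isomorphically onto the limit. Every element of $Z$ is congruent modulo $Z_0$ to a coboundary at some level $\lambda'$. For fixed $\lambda'$, such elements form the continuous image of a Banach space. By the Baire and open mapping theorems, one of these images is all of $Z$. This proves \eqref{rank}.

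Choose $\lambda<\lambda'$ such that \eqref{rank} holds for all $a$. By Proposition \ref{subdivide}, we can subdivide $Q$ until all the weights at level $\lambda'$ are at most $\epsilon$, without changing the maps in \eqref{rank}. By Proposition \ref{shrink} with $i_0=i$, we can then compute these maps on the domains
\[
U^{\mathrm{af}}(\lambda)\subset U^{\mathrm{af}}(\lambda').
\]
Both domains project to $U_0$.

By Proposition \ref{components}, the character $b+\nu$ is trivial on the stabilizer of each component of $U_0$. So there is a locally constant function $\Phi:U_0\to\mu_n$ which transforms by this character. Multiplication by $\Phi$ preserves gauge invariance and commutes with all the operators \eqref{series}. It is therefore an automorphism of both complexes $K(U^{\mathrm{af}})$. It commutes with restriction and shifts the grading by $b+\nu$. Hence the ranks in \eqref{rank} agree for $a$ and $a+b+\nu$. \qed

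\subsection{Proof of Theorem \ref{main}}
In the coordinates $(a+\nu,b+\nu)$, the two operations of Theorem \ref{sectors} are the elementary matrices which generate $\SL_2(\BZ/n)$. Since $2\nu=0$, the rotation in this group gives
\[
\dim\SH_i(M)^b_a=\dim\SH_i(M)^{-a}_b .
\]
This exchanges the index sets $m\hat\Gamma\times m'\hat\Gamma$ and $m'\hat\Gamma\times m\hat\Gamma$ in Lemma \ref{quot}. The factor in front of the sum is symmetric in $m$ and $m'$, and the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. Abouzaid, C. Manolescu, {\em A sheaf-theoretic model for $SL(2,\BC)$ Floer homology,} J. Eur. Math. Soc. 22 (2020).

\bibitem{Al} A. Alekseev, {\em Integrability in the Hamiltonian Chern--Simons theory,} St. Petersburg Math. J. 6 (1995).

\bibitem{Ba} J. Barrett, {\em Skein spaces and spin structures,} Math. Proc. Cambridge Philos. Soc. 126 (1999).

\bibitem{BBJ} D. Ben-Zvi, A. Brochier, D. Jordan, {\em Integrating quantum groups over surfaces,} J. Topol. 11 (2018).

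\bibitem{CGM} A. Connes, M. Gromov, H. Moscovici, {\em Conjecture de Novikov et fibr\'es presque plats,} C. R. Acad. Sci. Paris 310 (1990).

\bibitem{Co} J. Cooke, {\em Excision of skein categories and factorisation homology,} Adv. Math. 414 (2023).

\bibitem{Dr} V. Drinfeld, {\em Quasi-Hopf algebras,} Leningrad Math. J. 1 (1990).

\bibitem{GaJS} I. Ganev, D. Jordan, P. Safronov, {\em The quantum Frobenius for character varieties and multiplicative quiver varieties,} arXiv:1901.11450.

\bibitem{GWZ} M. Groechenig, D. Wyss, P. Ziegler, {\em Mirror symmetry for moduli spaces of Higgs bundles via p-adic integration,} Invent. Math. 221 (2020).

\bibitem{GJS} S. Gunningham, D. Jordan, P. Safronov, {\em The finiteness conjecture for skein modules,} Invent. Math. 232 (2023).

\bibitem{GJV} S. Gunningham, D. Jordan, M. Vazirani, {\em Skeins on tori,} preprint, 2024.

\bibitem{HT} T. Hausel, M. Thaddeus, {\em Mirror symmetry, Langlands duality, and the Hitchin system,} Invent. Math. 153 (2003).

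\bibitem{Ha} T. Hayashi, {\em $q$-analogues of Clifford and Weyl algebras: spinor and oscillator representations of quantum enveloping algebras,} Comm. Math. Phys. 127 (1990).

\bibitem{Jo} D. Jordan, {\em Langlands duality for skein modules of 3-manifolds,} arXiv:2302.14734.

\bibitem{JR} D. Jordan, I. Romaidis, {\em Finiteness and holonomicity of skein modules,} preprint, 2025.

\bibitem{KW} A. Kapustin, E. Witten, {\em Electric-magnetic duality and the geometric Langlands program,} Commun. Number Theory Phys. 1 (2007).

\bibitem{Ka} \v{S}. Kaubrys, {\em Cohomological Donaldson--Thomas theory for local systems on the 3-torus,} preprint, 2024.

\bibitem{KaW} D. Kazhdan, H. Wenzl, {\em Reconstructing monoidal categories,} Adv. Soviet Math. 16 (1993).

\bibitem{LP} L. Le Bruyn, C. Procesi, {\em Semisimple representations of quivers,} Trans. Amer. Math. Soc. 317 (1990).

\bibitem{Ma} J. March\'e, {\em The Kauffman skein algebra of a surface at $\sqrt{-1}$,} Math. Ann. 351 (2011).

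\bibitem{MS} D. Maulik, J. Shen, {\em Endoscopic decompositions and the Hausel--Thaddeus conjecture,} Forum Math. Pi 9 (2021).

\bibitem{MR} J. McConnell, J. Robson, {\em Noncommutative Noetherian rings,} Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem{OA} OpenAI, {\em P=W in composite rank for fixed determinant,} preprint, 2026.

\bibitem{Sa} C. Sabbah, {\em Syst\`emes holonomes d'\'equations aux $q$-diff\'erences,} in: D-modules and microlocal geometry, de Gruyter, 1993.

\bibitem{Su} T. Su, {\em The P=W conjecture for reductive groups,} arXiv:2611.39492.

\bibitem{Wo} L. Woodward, {\em The classification of principal $PU_n$-bundles over a 4-complex,} J. London Math. Soc. 25 (1982).

\end{thebibliography}
\end{document}
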